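# Self-Simulating Algebras as Quantum Spin Chains: Frustration-Freeness Is Undecidable in One Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper shows that no algorithm can decide whether a translation-invariant nearest-neighbor interaction on a quantum spin chain is frustration-free. The same construction shows that, over any field, no algorithm can decide whether a quadratic algebra is finite dimensional. As in Ragone's parent property for the $SO(n)$ AKLT chains, a two-site interaction which spells out the relations of an algebra controls its ground states on lengths far beyond its range. We construct an algebra which simulates a coarser version of itself, so that these lengths become unbounded. The classical patterns such chains can enforce turn out to be exactly the effectively closed subshifts. We deduce that the spectral gap and the parent property are undecidable even for chains known to be frustration-free. We also determine all residual entropies of rational frustration-free chains, and find such a chain with no computable zero-energy state. Chapters 1 and 2 give an overview and background, and the new results occupy Chapters 3 to 5.

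# Chapter 1. Introduction

Take a box of dominoes, with an unlimited supply of each kind, and try to lay them in an endless line so that touching ends match. It does not take long to learn whether this can be done. If there are $d$ kinds, a line of $d+1$ pieces must repeat one of them, and the stretch between the repeats can be copied forever. Now play the same game with square tiles on a floor. Berger proved that no algorithm can tell whether the floor can be covered [Ber66]. The second dimension gives the tiles room to record a computation, one row for each moment of time.

This paper is about the quantum version of the game on a line. We place a $d$-level spin on each site and choose one positive operator $h$ acting on two neighbors. The chain is *frustration-free* if, for every length, some nonzero vector is annihilated by all the translates of $h$. Many of the exactly solvable chains have this property, and the standard methods for proving a spectral gap assume it. Can one tell, by looking at $h$, whether it holds?

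For diagonal $h$ this is the domino game. For $d=2$, Bravyi and Gosset determined which interactions are frustration-free and which of these are gapped [BG15]. Generic interactions with larger $d$ were studied in [MFG+10]. On the square lattice, Berger's theorem already gives undecidability, and Shiraishi has recently examined the logical status of the problem there [Shi26].

The known hardness results for chains do not reach the question. Gottesman and Irani treat a given finite length [GI13]. The undecidability of the spectral gap [CPW15] was brought down to one dimension in [BCLP20], but there competing energies cut the chain into computing segments, so frustration is built in. To the best of our knowledge, the question for chains has remained open.

A suggestive example appears in Ragone's thesis [Rag24] on the $SO(n)$ AKLT chains of [TZX08]. Their interaction is nothing but the defining relations of a Clifford algebra. Using the intersection property, Ragone proves that it has no ground states besides the Clifford matrix product states, although their injectivity length grows without bound with $n$. For even $n$, it even selects two 2-periodic states which agree on every interval shorter than $n/2$. The length on which a two-site interaction imposes structure is therefore set by the algebra it presents. We will design an algebra for which there is no largest such length.

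This leads to a question in algebra: is it decidable whether a quadratic algebra is finite dimensional? The classical undecidability arguments need inhomogeneous relations, since a finitely presented graded algebra has a decidable word problem. Anick showed that equality of Hilbert series is undecidable [Ani85], but we know of no answer for finite dimensionality.

The obstacle is easy to describe. Relations can imitate a Turing machine, and can annihilate every word in which the machine halts. But a long word with no machine in it, or with a machine stuck in some meaningless state, survives either way. We need *every* long word to carry out long computations correctly.

We achieve this by self-simulation, an idea we borrow from Gács's cellular automata [Gác86] and the fixed-point tile sets of Durand, Romashchenko and Shen [DRS12]. Those constructions use time or a second dimension of space. In ours, that role is played by the superposition of all the ways to rewrite a word. The closest algebraic relatives we know are the finitely presented nil semigroup of [IK14] and the finitely presented nil algebra of [Ope26]. We use neither.

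## 1.1 Outline and Novel Contributions

In Chapter 2, we recall the dictionary between frustration-free chains, quadratic algebras and rewriting rules, with the $SO(n)$ AKLT chain as the guiding example. This material is elementary, and Hamiltonians built from rewriting rules are well known [BCM+12, BGKL24].

In Chapter 3, we show how one rule can simulate another. The important feature of Proposition 3.2 is that it applies to every surviving word, with no initial condition or boundary to rely on.

In Chapter 4, we close the loop. Theorem 4.3 shows that every effectively closed subshift is the set of patterns of a conserved label in the zero-energy states of a nearest-neighbor chain. Classical local rules achieve this only with extra dimensions [Hoc09, AS13, DRS12].

In Chapter 5, we draw the consequences. Theorem 5.1 is the central result: **frustration-freeness of translation-invariant nearest-neighbor chains is undecidable, and so is finite dimensionality of quadratic algebras.** The local dimension is part of the input, and Corollary 5.3 shows that it has to be. Corollary 5.2 gives the version for qubits with finite range. Theorem 5.4 produces quasicrystalline order, uncomputable ground states and all possible residual entropies. Finally, Theorem 5.5 treats the spectral gap and the parent property.

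# Chapter 2. Frustration-Free Chains and Quadratic Algebras

## 2.1 Setup

Let $A$ be a finite alphabet, and let each site carry $\mathbb C^A$. An *interaction* is an operator $h\ge0$ on $\mathbb C^A\otimes\mathbb C^A$. It is *rational* if its matrix entries are. Write

$$H_\ell=\sum_{j=1}^{\ell-1}h_{j,j+1},\qquad \mathcal G_\ell=\ker H_\ell=\bigcap_{j=1}^{\ell-1}\ker h_{j,j+1}.\tag{2.1}$$

The last equality is the intersection property. We call $h$ **frustration-free** if $\mathcal G_\ell\neq\{0\}$ for every $\ell$. Such an $h$ is **gapped** if the nonzero eigenvalues of $H_\ell$ are bounded away from zero uniformly in $\ell$. Since $\mathcal G_{\ell+\ell'}\subseteq\mathcal G_\ell\otimes\mathcal G_{\ell'}$, it has a **residual entropy**

$$s(h)=\lim_{\ell\to\infty}\frac{\log\dim\mathcal G_\ell}{\ell}=\inf_\ell\frac{\log\dim\mathcal G_\ell}{\ell}.\tag{2.2}$$

A **zero-energy state** is a state $\omega$ of the infinite chain with $\omega(h_{j,j+1})=0$ for all $j\in\mathbb Z$.

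## 2.2 Warm-up: the $SO(n)$ AKLT Chain

Let $A=\{1,\dots,n\}$ and $h=\mathbb 1+\mathrm{SWAP}-2|\xi\rangle\langle\xi|$, where $|\xi\rangle=n^{-1/2}\sum_i|ii\rangle$. The range of $h$ is spanned by $|ij\rangle+|ji\rangle$ and $|ii\rangle-|jj\rangle$ for $i\ne j$. By (2.1), a vector $\sum_w\psi(w)|w\rangle$ lies in $\mathcal G_\ell$ exactly when $\psi$ respects the relations

$$\gamma_i\gamma_j=-\gamma_j\gamma_i,\qquad \gamma_i\gamma_i=\gamma_j\gamma_j\qquad(i\neq j).$$

So ground states are linear functionals on the degree $\ell$ part of a quadratic algebra. The parent property of [Rag24] says that these are exactly the Clifford matrix product states.

Notice how information travels. Two equal letters far apart may be carried next to each other, changed together, and carried back. This constrains $\psi$, even though no term of the Hamiltonian touches both sites. Our rules will share this feature, but drop the signs and allow some products to vanish.

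## 2.3 Rules

**Definition 2.1.** A **rule** $R$ on $A$ consists of a set $F\subseteq A^2$ of *forbidden pairs* and a symmetric relation $\leftrightarrow$ on $A^2$.

A *move* replaces two adjacent letters $ab$ of a finite or bi-infinite word by $a'b'$, where $ab\leftrightarrow a'b'$. Words joined by finitely many moves are *equivalent*. The **death time** $D(w)$ is the least number of moves needed to turn $w$ into a word containing a forbidden pair. We call $w$ **alive** if $D(w)=\infty$.

Being alive is a property of equivalence classes. Let $h_R$ be the orthogonal projection onto the span of the vectors $|ab\rangle$ with $ab\in F$ and $|ab\rangle-|a'b'\rangle$ with $ab\leftrightarrow a'b'$. It is rational. For a field $\Bbbk$, let $\Bbbk[R]$ be the algebra with generators $A$ and the corresponding relations $ab=0$ and $ab=a'b'$.

**Lemma 2.2.** *The number of alive classes of length $\ell$ equals both $\dim\mathcal G_\ell$ and the dimension of the degree $\ell$ part of $\Bbbk[R]$. The following are equivalent: $h_R$ is frustration-free; $\Bbbk[R]$ is infinite dimensional; there is an alive bi-infinite word.*

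*Proof.* By (2.1), $\sum_w\psi(w)|w\rangle\in\mathcal G_\ell$ exactly when $\psi$ is constant on classes and vanishes on words with a forbidden pair. The same conditions on a $\Bbbk$-valued $\psi$ describe the dual of the degree $\ell$ part of $\Bbbk[R]$. This proves the first claim.

A finite sequence of moves ending in a forbidden pair involves finitely many sites. Hence a word is alive exactly when all its finite factors are. By compactness, alive words of every length exist exactly when a bi-infinite one does. ∎

The same observation shows that $\{w\in A^{\mathbb Z}:D(w)\ge t\}$ is closed for every $t$.

## 2.4 Labels and Subshifts

Suppose each letter carries a label from a finite set $\Sigma$. For a word $u$ over $\Sigma$, let $\Pi^u$ project onto the basis vectors with labels $u$. We say $h$ **conserves labels** if it commutes with $\Pi^u$ for all $u\in\Sigma^2$. Let $X(h)$ be the set of $x\in\Sigma^{\mathbb Z}$ such that some zero-energy state has labels $x$ with probability one.

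An **effectively closed subshift** is the set of sequences in $\Sigma^{\mathbb Z}$ avoiding a list of nonempty words printed by a Turing machine. The list may be infinite, and the subshift may be empty. The *entropy* of a nonempty subshift is the exponential growth rate of its number of factors of length $\ell$.

**Lemma 2.3.** *Let $h$ be rational and conserve labels. Then $X(h)$ is an effectively closed subshift, and in every zero-energy state the labels lie in $X(h)$ with probability one. If $h=h_R$ and the moves of $R$ preserve labels, then $X(h)$ is the set of label sequences of alive bi-infinite words.*

*Proof.* Call $u$ *impossible* if, for some $r\ge0$, the projection $\Pi^u$ on the middle sites annihilates $\mathcal G_{|u|+2r}$. Linear algebra over $\mathbb Q$ lets us list the impossible words. Each has probability zero in every zero-energy state.

Now suppose $x$ has no impossible factor. Since $h$ conserves labels, each interval $[-\ell,\ell]$ has a zero-energy unit vector with labels given by $x$. Extend these to states of the infinite chain and take a weak-$*$ limit point. This shows $x\in X(h)$. So $X(h)$ is the subshift avoiding the impossible words.

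For $h=h_R$, such a vector exists exactly when an alive word on $[-\ell,\ell]$ has these labels. The last claim follows by compactness. ∎

# Chapter 3. One Rule Simulating Another

In Section 3.1 we store each letter of a given rule $R'$ in a block of cells, and describe an automaton which inspects two neighboring blocks. In Section 3.2 we turn this automaton into a new rule, and in Section 3.3 we prove that the new rule simulates $R'$.

From now on, every letter includes a fixed-length word over $\Sigma$, called its **background**. Moves never change backgrounds. The background of a word is the concatenation of those of its letters.

## 3.1 Blocks, Zones and Tests

Fix $N,n\ge1$, put $L=2n+2$, and let $R'$ be a rule on $\Sigma^{NL}\times\{0,1\}^n$.

The *content* of a cell is a background in $\Sigma^N$ together with one bit. A **block** is a string of $L$ cells. We read its bits as

$$b_1\,u_0\,u_1\,b_L,\qquad u_0,u_1\in\{0,1\}^n.$$

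The bits $b_1,b_L$ are *selectors*, and $u_0,u_1$ are *registers*. The **value** of the block is the letter of $R'$ formed by its background and the register $u_{b_1\oplus b_L}$, where $\oplus$ is addition mod 2. The other register is *spare*. Thus we can prepare a new value bit by bit, and then install it by flipping one selector.

A **zone** is a pair of adjacent blocks, with positions $1,\dots,2L$. For a zone with contents $z$, let $\mathrm{val}(z)$ be its pair of values. Let $\bar z$ be $z$ with the selectors at positions $L$ and $L+1$ flipped. We define tests $P_0,\dots,P_{2L}$ as follows.

- $P_0(z)$ holds if $\mathrm{val}(z)$ is forbidden in $R'$.
- $P_L(z)$ holds if $\mathrm{val}(z)=\mathrm{val}(\bar z)$ or $\mathrm{val}(z)\leftrightarrow\mathrm{val}(\bar z)$ in $R'$.
- If position $i$ lies in a register, $P_i(z)$ holds if that register is spare.
- $P_1$, $P_{L+1}$ and $P_{2L}$ always hold.

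**Definition 3.1.** An **automaton** $V$ consists of a finite set $Q$ of states, a position map $p:Q\to\{1,\dots,2L\}$, and a transition map $\delta:Q\times(\Sigma^N\times\{0,1\})\to Q$ which changes the position by at most one. On a zone $z$ it *runs* by iterating $q\mapsto\delta(q,z_{p(q)})$. We require:

1. There are distinct states $\mathrm{acc},\mathrm{rej},q_0,\dots,q_{2L}$. The first three have position $1$, and $p(q_i)=i$ for $i\ge1$.
2. The states $\mathrm{acc}$ and $\mathrm{rej}$ are fixed by $\delta$. Every run, from any state and on any $z$, reaches one of them.

We say $V$ **verifies** $R'$ if, for all $i$ and $z$, the run from $q_i$ reaches $\mathrm{acc}$ exactly when $P_i(z)$ holds.

## 3.2 The Simulating Rule

Given an automaton $V$ and a set $W\subseteq\Sigma^{2N}$, we define a rule $S(V,W)$. Its definition does not mention $R'$, which will matter in Chapter 4.

A letter consists of a cell content, a coordinate $c\in\mathbb Z/2L\mathbb Z$, and two track symbols from $Q\sqcup\{\triangleright,\triangleleft\}$. The *position* of the cell on track $\epsilon\in\{0,1\}$ is the representative of $c+\epsilon L$ in $\{1,\dots,2L\}$. When coordinates increase by one from cell to cell, each track cuts the word into zones. Every pair of adjacent blocks is then a zone on exactly one track.

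A pair of letters is **well-formed** if it meets these conditions.

- The coordinate increases by one.
- On each track, a state $q$ occurs only at position $p(q)$. Position $1$ does not hold $\triangleleft$, and position $2L$ does not hold $\triangleright$.
- On each track, two cells in the same zone read $\triangleright\triangleright$, $\triangleright q$, $q\triangleleft$ or $\triangleleft\triangleleft$, with $q\in Q$.
- If the cells lie in different blocks, their bits are equal.

A word is well-formed if all its pairs are. Each complete zone then reads $\triangleright\cdots\triangleright q\triangleleft\cdots\triangleleft$ on its track. We call $q$ the **head** of the zone.

A pair is **forbidden** if it is not well-formed, if it contains $\mathrm{rej}$ or $q_0$, or if its background lies in $W$. The **moves** are the following changes between well-formed pairs, together with their reverses.

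- **Step.** A head $q$ in a cell with content $y$ becomes $q'=\delta(q,y)$. It stays in its cell, or moves within its zone by $q\triangleleft\to\triangleright q'$ or $\triangleright q\to q'\triangleleft$, as $p(q')$ requires.
- **Write.** The bit of a register cell flips, provided each track of this cell holds $q_i$, where $i$ is the position of the cell on that track.
- **Switch.** The two selectors at a block boundary both flip, provided the zone ending there has head $q_{2L}$, the zone centered there has head $q_L$, and the zone beginning there has head $q_1$.

The three heads in a switch lie in the two cells at the boundary, so all of these are two-site moves.

Think of the state $q_i$ as a permit. A head at rest in $\mathrm{acc}$ obtains it by running *backwards* along an accepting run. Determinism makes this safe, as in Post's treatment of the word problem [Pos47].

## 3.3 Proving the Simulation

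In a well-formed word $w$, call a block *inner* if both zones containing it are complete. Let $\mathrm{val}(w)$ be the word formed by the values of the inner blocks. In a bi-infinite word, every block is inner.

In the other direction, let $v$ be any bi-infinite word over the alphabet of $R'$. Define $\mathrm{enc}(v)$ by storing its $j$th letter in the block of cells $jL,\dots,jL+L-1$. We give cell $0$ the coordinate $1$, and set all selectors and spare registers to zero and all heads to $\mathrm{acc}$. This word is well-formed and has the same background as $v$.

Finally, for any rule $R$, let $g_R(\ell)$ be the largest number of alive classes sharing one background, among words with at most $\ell$ letters.

**Proposition 3.2.** *Suppose $V$ verifies $R'$, and let $S=S(V,W)$.*

*(a) If a finite or bi-infinite word $w$ with at least two letters is alive for $S$, then $\mathrm{val}(w)$ is alive for $R'$.*

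*(b) If no pair in $\mathrm{enc}(v)$ has background in $W$, then $D(\mathrm{enc}(v))\ge D(v)+1$.*

*(c) There is a constant $C$ such that $g_S(\ell)\le C\,g_{R'}(\ell/L)$ for all $\ell$.*

*Proof.* Call a complete zone *good* if the run from its head reaches $\mathrm{acc}$.

**Alive words can perform every move of $R'$.**

Let $w$ be alive. Every word equivalent to $w$ is alive, and so is well-formed. All its complete zones are good, since otherwise steps would produce $\mathrm{rej}$.

In a good zone where $P_i(z)$ holds, we can steer the head to $q_i$. We run it forward to $\mathrm{acc}$, and then backward along the run from $q_i$. This changes no bit and no other head.

By steering two heads and writing, we can flip any spare bit of an inner block. Now take a move $ab\leftrightarrow a'b'$ of $R'$ on two adjacent inner blocks. Write the bit strings of $a'$ and $b'$ into their spare registers. Then $P_L$ holds in the zone formed by these blocks. The two neighboring zones are complete, and $P_{2L}$ and $P_1$ always hold. So we can steer the three heads and switch. This performs the move and changes no other value.

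Thus every word equivalent to $\mathrm{val}(w)$ is the value of a word equivalent to $w$. If one of them contained a forbidden pair, $P_0$ would hold in that zone. We could then steer its head to $q_0$, contradicting that $w$ is alive. This proves (a).

**Encoded words can perform nothing else.**

The word $\mathrm{enc}(v)$ is well-formed and all its zones are good. We claim that each move preserves both properties. This is clear for well-formedness. A step in either direction does not change where a run ends. A write or switch changes the contents only of zones whose heads hold the required permits. These zones are good, so the corresponding tests hold before the move. They still hold afterwards, because a write changes no selector and $P_L(\bar z)=P_L(z)$. So the zones remain good.

It follows that writes affect only spare registers. It also follows that a switch changes the value by one move of $R'$, or not at all.

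Suppose now that $t$ moves from $\mathrm{enc}(v)$ produce a forbidden pair. This pair is well-formed, has background outside $W$, and does not contain $\mathrm{rej}$. Hence it contains $q_0$. That zone is good, so $P_0$ holds and the value contains a forbidden pair. At least $D(v)$ of the moves were therefore switches. At least one more was a step, because $\mathrm{enc}(v)$ contains no $q_0$. This proves (b).

**A normal form.**

Fix one representative of each class of finite $R'$-words. Let $w$ be alive with more than $6L$ letters. By the first part of the proof, we may move until its value is the chosen representative $v$.

Next we set to zero the selectors at each boundary between inner blocks. Where they equal one, we copy the two values into the spare registers and switch, which $P_L$ allows. Then we clear the spare registers of the inner blocks, and run the head of every complete zone to $\mathrm{acc}$.

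The resulting word is determined by its background, its first and last $3L$ letters, and $v$. The first two of these also determine the background of $v$. If $w$ has at most $\ell$ letters, then $v$ has at most $\ell/L$. There are boundedly many choices for the end letters, and boundedly many words with at most $6L$ letters. This proves (c). ∎

# Chapter 4. A Rule Simulating Itself

We want an infinite sequence of rules, each simulating the next. A letter must hold an entire state of the automaton, yet that automaton must check a rule with even larger letters. This is possible because checking one step of a Turing machine takes far less memory than storing its configuration. In Section 4.1 we attach a rule to every program, and in Section 4.2 we choose the program, following the method of [DRS12]. Section 4.3 contains the resulting theorem.

## 4.1 A Family of Rules

Our Turing machines are deterministic. They have a two-way read-only input tape with end markers, and a binary work tape which is initially zero. A *program* $\pi$ is a binary string listing a transition table, with control states numbered below $|\pi|$. An *enumerator* $e$ is a program which takes no input and prints a list of nonempty words over $\Sigma$, at most one symbol per step. Constants in Sections 4.1 and 4.2 depend only on $\Sigma$.

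Call $\tau=(\pi,e,m,N)$ **admissible** if

$$m\ge m_*,\qquad |\pi|+|e|\le m,\qquad 1\le N\le2^{\sqrt m}.$$

For such a tuple, put

$$n=2m,\qquad L=4m+2,\qquad r=\lfloor m/20\rfloor,\qquad \tau^+=(\pi,e,2m,NL).$$

For a zone $z$ and $0\le i\le2L$, let $\langle\tau,i,z\rangle$ be the following input. It begins with a header listing $\pi,e,m,N$ and the $r$-digit binary expansion of $i$. It continues with $z$, written cell by cell. Its length is $O(m2^{\sqrt m})$. We fix the constant $m_*\ge20$ so large that this length is below $2^r$, and that $\tau^+$ is admissible whenever $\tau$ is.

**The automaton $V(\tau)$.** Its *running states* are the tuples $(i,t,\kappa,j,j',\zeta)$. Here:

- $i$ is a test index and $0\le t<2^r$ is a clock;
- $\kappa$ is a control state of $\pi$;
- $j$ is a location on the input tape and $1\le j'\le r$ is a location on the work tape;
- $\zeta\in\{0,1\}^r$ is the content of the work tape.

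The position of a running state is the cell of $z$ containing location $j$. We count everything left of $z$ with cell $1$, and the right end marker with cell $2L$. The scanned symbol of $\langle\tau,i,z\rangle$ is then determined by the state and the content of that cell.

There are also states $\mathrm{acc}_k$ and $\mathrm{rej}_k$ at each position $k$. These walk left until they stop at $\mathrm{acc}=\mathrm{acc}_1$ and $\mathrm{rej}=\mathrm{rej}_1$.

A running state at position $k$ passes to $\mathrm{acc}_k$ if $\kappa$ is accepting. Otherwise it performs one instruction of $\pi$ and increases its clock by one. If no instruction applies, or if some field would leave its range, it passes to $\mathrm{rej}_k$ instead. The clock ensures that every run ends, whatever state it starts from.

The state $q_i$ has test index $i$, clock zero, the initial control state, $j'=1$ and $\zeta=0$. Its input head is on the first symbol of cell $\max(i,1)$. So $V(\tau)$ is an automaton in the sense of Definition 3.1.

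**The rule $R(\tau)$.** Let $W(\tau)\subseteq\Sigma^{2N}$ consist of the words containing a factor which $e$ prints within $\lfloor\log_2m\rfloor$ steps.

A track symbol of $S(V(\tau),W(\tau))$ can be coded by a three-bit tag and six fields of $r$ bits. Apart from its background, a letter therefore needs

$$1+r+2(6r+3)\le m$$

bits. We set unused bits to zero. Let $R(\tau)$ be this rule, written on the alphabet $\Sigma^N\times\{0,1\}^m$. A pair containing a string which is not a code is forbidden and takes part in no move. This convention does not affect Proposition 3.2.

## 4.2 Closing the Loop

The alphabet of $R(\tau^+)$ is $\Sigma^{NL}\times\{0,1\}^n$. So it makes sense to ask whether $V(\tau)$ verifies $R(\tau^+)$.

**Lemma 4.1.** *There are a machine $M$ and a constant $C$ with the following property. For every admissible $\tau$ and all $i,z$, the machine $M$, started anywhere on the input $\langle\tau,i,z\rangle$, halts using at most $C\sqrt m$ work cells. It accepts exactly when $P_i(z)$ holds for $R'=R(\tau^+)$.*

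*Proof.* The machine rewinds and reads $m$, $N$ and $i$. A location in its own input, or in an input belonging to $\tau^+$, is a number with $O(\sqrt m)$ bits. With a bounded number of such pointers, $M$ can read selectors and fetch any symbol of the four letters in $\mathrm{val}(z)$ and $\mathrm{val}(\bar z)$. It never copies a whole letter. This settles all tests except $P_0$ and $P_L$.

Call the clock and work tape fields of these letters *long*, and the other fields *short*. In a valid code, each short field holds a number with $O(\sqrt m)$ bits. So $M$ can check that its leading digits vanish and copy it to the work tape.

**Forbidden pairs.** From the short fields, $M$ checks ranges, computes positions and decides well-formedness. To recognize valid codes and the distinguished states, it need only check in addition that certain fields are zero, which takes a scan. To test membership in $W(\tau^+)$, it simulates $e$ for $\lfloor\log_2 2m\rfloor$ steps in space $O(\log m)$. It then searches the background for each printed word.

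**Moves.** Equality of pairs, writes and switches are recognized by scans. For a step, $M$ tries each track, each cell and each direction of the move.

Given a running state of $V(\tau^+)$, it first finds the scanned input symbol. This may be an end marker or a header symbol, which $M$ can compute from $\tau$ and the test index of that state. Otherwise it is a symbol of the cell content, which $M$ can fetch. Next $M$ fetches the scanned work bit, and looks up the instruction in the string $\pi$ on its own input tape.

Finally it compares the result with the claimed successor. It compares short fields directly and work tapes bit by bit. It checks the clock increment, or overflow, in one scan with a carry bit. The transitions of the remaining states involve only short fields. Another scan confirms that the rest of the pair changes only as a step prescribes.

Each operation halts and uses $O(\sqrt m)$ work cells. ∎

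Notice that $M$ checks a single instruction of $\pi$ and never runs it. Thus $M$ is defined without circularity, and we are free to hand it its own program $\pi_M$.

**Corollary 4.2.** *There is a constant $m_{**}\ge m_*$ such that $V(\tau)$ verifies $R(\tau^+)$ for every admissible $\tau=(\pi_M,e,m,N)$ with $m\ge m_{**}$.*

*Proof.* On $\langle\tau,i,z\rangle$, the machine $M$ halts and uses at most $C\sqrt m$ work cells. It cannot repeat a configuration, so it takes $2^{O(\sqrt m)}$ steps. For large $m$, these bounds are below $r$ and $2^r-1$. The run of $V(\tau)$ from $q_i$ then follows $M$ to its end, and Lemma 4.1 gives the claim. ∎

## 4.3 Every Effectively Closed Subshift Occurs

**Theorem 4.3.** *Fix $\Sigma$. Given an enumerator $e$ of the forbidden words of a subshift $X\subseteq\Sigma^{\mathbb Z}$, one can compute a rule $R$ whose moves preserve labels and for which*

$$X(h_R)=X.$$

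*If $X$ is nonempty, then $s(h_R)$ equals the entropy of $X$.*

Together with Lemma 2.3, this says that the sets $X(h)$ of rational label-conserving interactions are exactly the effectively closed subshifts.

*Proof.* Let $m_0=\max(m_{**},|\pi_M|+|e|)$ and $\tau_0=(\pi_M,e,m_0,1)$. Define $\tau_{k+1}=\tau_k^+$, write $\tau_k=(\pi_M,e,m_k,N_k)$, and put $R_k=R(\tau_k)$. Then

$$m_k\to\infty,\qquad N_k\to\infty,\qquad m_k/N_k\to0.$$

By Corollary 4.2, Proposition 3.2 applies to every pair $R_k,R_{k+1}$. We take $R=R_0$, which is computable from $e$. Since $N_0=1$, the background of each letter is a single label. By Lemma 2.3, we must identify the backgrounds of the alive bi-infinite words.

**Every such background lies in $X$.**

Let $w_0$ be alive for $R_0$, with background $x$. By Proposition 3.2(a), each $w_{k+1}=\mathrm{val}(w_k)$ is alive for $R_{k+1}$. The letters of $w_k$ cut $x$ into intervals of length $N_k$.

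Let $u$ be printed by $e$. Choose $k$ so large that $|u|\le N_k$ and that $u$ is printed within $\lfloor\log_2m_k\rfloor$ steps. An occurrence of $u$ in $x$ would lie under two adjacent letters of $w_k$, and this pair would be forbidden. So $u$ does not occur, and $x\in X$.

**Every $x\in X$ is such a background.**

For each $k$, take any bi-infinite word over the alphabet of $R_k$ whose $j$th letter has background $x_{jN_k}\cdots x_{(j+1)N_k-1}$. It need not be alive. Apply $\mathrm{enc}$ to it $k$ times. This gives a word $w^{(k)}$ for $R_0$ with background $x$.

Since $x$ contains no word printed by $e$, Proposition 3.2(b) applies at every stage. Hence $D(w^{(k)})\ge k$. The sets $\{D\ge t\}$ are closed, so every limit point of the $w^{(k)}$ is alive, and it has background $x$.

**The simulation carries no entropy.**

Let $\beta(\ell)$ count the backgrounds of alive words of length $\ell$. By Lemma 2.2,

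$$\beta(\ell)\le\dim\mathcal G_\ell\le\beta(\ell)\,g_{R_0}(\ell).$$

Iterating Proposition 3.2(c) gives, for every $k$,

$$g_{R_0}(\ell)\le C_k\,g_{R_k}(\ell/N_k)\le C_k\,2^{m_k\ell/N_k}.$$

So $g_{R_0}$ grows subexponentially.

Let $\beta_X(\ell)$ count the factors of $X$ of length $\ell$. We have shown that $\beta(\ell)\ge\beta_X(\ell)$. Conversely, fix $a\ge1$. By compactness and the first part of the proof, there is a $b$ such that the middle $a$ labels of any alive word of length $a+2b$ form a factor of $X$. Hence

$$\beta(\ell)\le|\Sigma|^{a+2b}\,\beta_X(a)^{\ell/a}.$$

Let $\ell\to\infty$ and then $a\to\infty$. ∎

# Chapter 5. Undecidability in One Dimension

In Section 5.1 we answer the question of the introduction. In Section 5.2 we look at some of the ground states which Theorem 4.3 makes available. In Section 5.3 we return to the $SO(n)$ AKLT chains.

## 5.1 Frustration-Freeness Is Undecidable

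**Theorem 5.1.** *From a Turing machine $T$ one can compute a rule $R_T$ such that, for every field $\Bbbk$, the following are equivalent.*

1. *$T$ does not halt on the empty input.*
2. *The rational nearest-neighbor projection $h_{R_T}$ is frustration-free.*
3. *The quadratic algebra $\Bbbk[R_T]$ is infinite dimensional.*

*In particular, both frustration-freeness of translation-invariant chains and finite dimensionality of quadratic algebras are undecidable.*

*Proof.* Let $\Sigma$ have one letter. Let $e$ simulate $T$ and print this letter if $T$ halts. The subshift $X$ is nonempty exactly when $T$ does not halt. Take $R_T$ from Theorem 4.3. By Lemma 2.3, it has an alive bi-infinite word exactly when $X$ is nonempty. Now apply Lemma 2.2. ∎

Frustration is always witnessed on a finite chain, so the problem is exactly as hard as the halting problem. We may also trade local dimension for range.

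**Corollary 5.2.** *Frustration-freeness is undecidable for translation-invariant rational finite-range interactions on a chain of qubits.*

*Proof.* Definition 2.1 and Lemma 2.2 work unchanged with pairs replaced by words of any fixed length. Write the alphabet of $R_T$ as $\{1,\dots,d\}$ and put $c(a)=11\,0^a\,1\,0^{d+1-a}$. In a concatenation of these codes, $11$ occurs only at the start of a code.

Among binary words of length $2d+8$, forbid those which are not factors of a concatenation. Also forbid $c(a)c(b)$ whenever $ab$ is forbidden, and let $c(a)c(b)\leftrightarrow c(a')c(b')$ whenever $ab\leftrightarrow a'b'$.

In a bi-infinite word with no forbidden factor, every window of this length contains $11$, and every $11$ starts two consecutive codes. So the word is a concatenation, and its moves are exactly those of $R_T$. Hence one rule has an alive bi-infinite word exactly when the other does. ∎

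Let $\Lambda(d)$ be the least length such that, for every nearest-neighbor interaction of local dimension $d$, $\mathcal G_{\Lambda(d)}\ne\{0\}$ implies frustration-freeness. For dominoes, the length $d+1$ was enough.

**Corollary 5.3.** *$\Lambda(d)$ is finite for every $d$, but no computable function bounds it.*

*Proof.* Let $Z_\ell$ be the set of all complex $d^2\times d^2$ matrices whose translates on $\ell$ sites have a common nonzero null vector. It is defined by the vanishing of minors, and $Z_{\ell+1}\subseteq Z_\ell$. By the Hilbert basis theorem this sequence stabilizes, so $\Lambda(d)$ is finite. A computable bound would reduce frustration-freeness to one rank computation, contradicting Theorem 5.1. ∎

**Remark.** For each fixed $d$, some algorithm therefore decides the nearest-neighbor problem, although it cannot be found from $d$. So Theorem 5.1 cannot hold with both the local dimension and the range fixed. Compare [Shi26] for the square lattice.

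## 5.2 Some Unusual Ground States

Call a state *computable* if an algorithm approximates the entries of its reduced density matrices to any requested accuracy. Call a real number *right-computable* if it is the infimum of a computable sequence of rationals.

**Theorem 5.4.** *Among rational frustration-free nearest-neighbor interactions:*

*(a) some interaction has no zero-energy state which is both pure and periodic;*

*(b) some interaction has no computable zero-energy state;*

*(c) the values of $s(h)$ are exactly the nonnegative right-computable numbers.*

Parts (b) and (c) are one-dimensional quantum counterparts of the tiling theorems of Myers [Mye74] and of Hochman and Meyerovitch [HM10].

*Proof.* A binary word is *balanced* if the numbers of ones in any two factors of equal length differ by at most one. We use these standard facts [Lot02, Chapter 2].

- A balanced sequence has a density $\alpha$, and each factor $u$ has $|u|_1$ ones with $\big||u|_1-\alpha|u|\big|\le1$.
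- Every $\alpha\in[0,1]$ occurs. For irrational $\alpha$, these sequences are the Sturmian codings of the circle rotation by $\alpha$, which is a factor of their subshift.
- There are $O(\ell^3)$ balanced words of length $\ell$.

Let $K\subseteq[0,1]$ be nonempty, and suppose its complement in $\mathbb R$ is the union of a computable list of rational open intervals. Let $Y_K$ be the set of balanced sequences with density in $K$. It is obtained by forbidding the unbalanced words and the words $u$ for which

$$I_u=\left[\frac{|u|_1-1}{|u|},\frac{|u|_1+1}{|u|}\right]$$

misses $K$. By compactness of $I_u$, these words can be listed. So Theorem 4.3 applies to $Y_K$.

**Quasicrystalline order.** Take $K=\{\alpha\}$ with $\alpha=(\sqrt5-1)/2$. Pure states cluster [BR87, Theorem 2.6.10]. So a pure zero-energy state of period $k$ would give a measure on $Y_K$ which is mixing for the $k$-fold shift. Its image on the circle would be mixing for the irrational rotation by $k\alpha$, which is impossible. This proves (a).

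**Uncomputable states.** Take disjoint computably enumerable sets $B_0,B_1$ of positive integers which no computable set separates. Let $K$ consist of the numbers $\sum_k2\sigma_k3^{-k}$, where $\sigma_k\in\{0,1\}$ equals $0$ on $B_0$ and $1$ on $B_1$.

The intervals at stage $k$ of the Cantor set are at least $3^{-k}$ apart. So if $u$ is a factor of $Y_K$ of length $3^{k+1}$, then $I_u$ meets exactly one of them, and $u$ determines $\sigma_k$. We can thus compute a local projection $E_k$ which reads this digit from the labels.

Every zero-energy state has $\omega(E_k)=0$ on $B_0$ and $\omega(E_k)=1$ on $B_1$. Computing $\omega(E_k)$ to within $1/3$ would separate the two sets. This proves (b).

**Residual entropies.** By (2.2), every $s(h)$ is right-computable. Conversely, let $s\ge0$ be right-computable. Choose an integer $b$ with $\log b>s$, and put $\alpha=s/\log b$ and $K=[0,\alpha]$.

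Let $X$ consist of the sequences over $\{0,1,\dots,b\}$ whose pattern of nonzero letters lies in $Y_K$. This subshift is effectively closed. Its number of factors of length $\ell$ lies between $b^{\alpha\ell-1}$ and $O(\ell^3)\,b^{\alpha\ell+1}$. So its entropy is $s$, and Theorem 4.3 proves (c). ∎

## 5.3 The Spectral Gap and the Parent Property

Suppose we already know that a chain is frustration-free, because we have written down some of its ground states. We would next like to show that there are no others, and that there is a gap above them.

**Theorem 5.5.** *Let $h^0$ be a rational, frustration-free, gapped interaction with on-site space $\mathbb C^n$. From a Turing machine $T$ one can compute a rational frustration-free interaction $\tilde h$, on an on-site space containing $\mathbb C^n$, with the following properties.*

1. *If $T$ halts, then $\tilde h$ is gapped and $\ker\tilde H_\ell=\ker H^0_\ell$ for all large $\ell$.*
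2. *If $T$ does not halt, then $\ker\tilde H_\ell\supsetneq\ker H^0_\ell$ for all $\ell$. The spectrum of $\tilde H_\ell$ contains $1-\cos(\pi j/\ell)$ for $0\le j<\ell$, so $\tilde h$ is gapless.*

*Proof.* Let $A$ be the alphabet of $R_T$, and take the on-site space $\mathbb C^n\oplus(\mathbb C^A\otimes\mathbb C^2)$. Define $\tilde h$ on a pair of sites as follows.

- If both lie in the first summand, it is $h^0$.
- If both lie in the second, it is $h_{R_T}$ on the factors $\mathbb C^A$ plus $\frac12(\mathbb 1-\mathrm{SWAP})$ on the qubits.
- On mixed pairs, it is the identity.

The summand occupied by each site is conserved. Every mixed pattern costs energy at least one. When all sites lie in the first summand we recover $H^0_\ell$, so $\tilde h$ is frustration-free. It remains to consider the sector where all sites lie in the second.

If $T$ halts, the Hamiltonian of $h_{R_T}$ on some length $\ell_0$ has smallest eigenvalue $\eta>0$. By positivity, this sector has energy at least $\eta$ for every $\ell\ge\ell_0$. This gives the first claim.

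If $T$ does not halt, place a zero-energy vector on the factors $\mathbb C^A$. The qubits form a Heisenberg ferromagnet. With one flipped spin, its Hamiltonian is half the Laplacian of a path, whose eigenvalues are $1-\cos(\pi j/\ell)$. This gives the second claim. ∎

**Remark.** The frustrated chains of [BCLP20] have a fixed local dimension, while ours grows with $T$. We do not settle whether the gap of frustration-free nearest-neighbor chains is decidable in each fixed local dimension.

Now take $h^0$ to be the interaction of Section 2.2. It is a parent Hamiltonian for the $SO(n)$ AKLT states [Rag24], and it is gapped [FNW92, Nac96]. If $O(n)$ acts trivially on the second summand, then $\tilde h$ is $O(n)$-invariant.

**Corollary 5.6.** *Fix $n\ge3$. Consider the rational $O(n)$-invariant nearest-neighbor interactions whose on-site space contains $\mathbb C^n$ and which annihilate the $SO(n)$ AKLT states. No algorithm decides whether such an interaction is gapped, and none decides whether these are its only ground states on all sufficiently long chains.*
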